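\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Prop}[Cor]{Proposition}
\newtheorem{Lem}[Cor]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Cor]{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\eps}{\varepsilon}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\len}{length}

\begin{document}

\title{A Chabauty--Coleman bound in every dimension and rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

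\begin{abstract}
We solve, for large primes, the following problem: \emph{extend
Coleman's bound on rational points from curves to subvarieties of
abelian varieties, in any dimension and any Mordell--Weil rank}. Let $X$
be a smooth $n$-dimensional subvariety of a $g$-dimensional abelian
variety $A$ over $\Q$ of rank $r$, and let $p$ be a prime of good
reduction above an explicit threshold. Suppose that the subvarieties of
$X$ modulo $p$ satisfy Chabauty's inequality, as they do if $A$ is
geometrically simple modulo $p$ and $n+r\le g$. When $K_X$ is ample
modulo $p$, we show that $\#X(\Q)$ exceeds $\#X(\F_p)$ by at most
$(1+O_n(1/p))(K_X^n)p^{n-1}$. A bound of the same kind holds for points
of bounded degree on curves.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth subvariety of dimension $n$ in an abelian variety
$A$ of dimension $g$, both defined over $\Q$, and let $r$ be the rank of
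$A(\Q)$. The closure of $A(\Q)$ in $A(\Q_p)$ is a Lie group of dimension
at most $r$. Its intersection with $X(\Q_p)$ contains $X(\Q)$, and is
expected to be finite when $n+r\le g$. This paper concerns the
quantitative question: \emph{is the size of this intersection at most
the number of points of $X$ modulo $p$, plus an explicit error term of
lower order?}

For a curve in its Jacobian, finiteness is due to Chabauty \cite{Cha}.
Coleman \cite{Col} proved that $\#X(\Q)\le\#X(\F_p)+2g-2$ if $r<g$ and
$p>2g$ is a prime of good reduction. His proof is a $p$-adic Rolle
theorem: the zeros of an abelian integral on a residue disc are counted
by the zeros of its differential, and those form a canonical divisor.

In higher dimension one has to count common zeros of several integrals
in several variables. Ax's theorem \cite{Ax} accounts for their
non-isolated zeros (see \cite{Dog} for its use in Chabauty's method),
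but does not count the isolated ones. For symmetric powers of curves,
Klassen \cite{Kla} and Siksek \cite{Sik} developed the method, and Park
\cite{Par} obtained a bound by tropical geometry, conditional on a
hypothesis about the zero sets of the integrals; see \cite{GM}. The
closest result to ours is that of Caro and Pasten \cite{CP}, later
refined in \cite{BC}. For \emph{surfaces} and \emph{rank at most one},
under hypotheses on the reduction and for large $p$, they prove
\[
 \#X(\Q)\le\#X(\F_p)+\tfrac{p-1}{p-2}\,(p+4\sqrt p+3)\,(K_X^2).
\]
Rank one makes the problem one-dimensional, since the closure of $A(\Q)$
is then locally a one-parameter group. We know of no earlier bound of
this shape for surfaces in higher rank, or for general $n$ and $r$. The
uniform Mordell--Lang theorem \cite{GGK} is of a different nature: it
has no explicit constant, and it does not count points of the $p$-adic
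closure.

We answer the question for all $n$ and $r$. Suppose that modulo $p$ the
bundle $K_X$ is ample and every subvariety $Y\subset X$ of positive
dimension satisfies Chabauty's inequality
\begin{equation}\label{eq:chab}
 \dim Y+r\le\dim\gen Y,
\end{equation}
where $\gen Y$ is the abelian subvariety generated by $Y-Y$. For a
geometrically simple reduction \eqref{eq:chab} says that $n+r\le g$. For
$r=1$ it says that $X$ contains no translate of a nonzero abelian
subvariety. We prove that if $p$ exceeds the threshold \eqref{eq:p},
then
\begin{equation}\label{eq:intro}
 \#X(\Q)\le\#X(\F_p)+(K_X^n)\,(p+1)^{n-2}\,(p+1+b_n),
\end{equation}
with $b_1=0$, $b_2=22$ and $b_n\le(2n)^{n^2}$. For curves this is
Coleman's bound, and for surfaces the error term is $(p+23)(K_X^2)$.
Theorem~\ref{thm:main} is more general: it allows number fields,
arbitrary morphisms $X\to A$, and subvarieties violating
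\eqref{eq:chab}. Our threshold is much larger than Coleman's, and we do
not recover \cite{CP} for all the primes treated there. Small primes and
bad reduction are not addressed.

The level sets of the integrals are the leaves of a foliation, and the
main task is to bound intersection multiplicities with these leaves in
characteristic $p$. The topological method of Gabrielov and Khovanskii
\cite{GK} is not available there. We use instead the algebraic idea of
Binyamini and Novikov \cite{BN}, which resembles Kohn's algorithm
\cite{Koh}. One keeps a global algebraic ideal alongside a local
transcendental one, and alternately passes to the radical and adjoins a
Jacobian. The Jacobian is algebraic, and adjoining it costs little
because it lies in the socle of the local algebra. We carry this out in
every dimension, with a Frobenius argument that keeps the radical step
cheap. We record the outcome in cycles, as in the multiplicity estimates
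of Nesterenko \cite{Nes} and Binyamini \cite{Bin}, so that the local
bounds can be summed over $X(\F_p)$.

\section{Setup and notation}

Let $F$ be a finite extension of $\Q_p$, with ring of integers $\cO$,
uniformizer $\pi$, ramification index $e_F$ and residue field $\F_q$.
Put $k=\overline\F_q$. Let $\cX$ be a smooth projective $\cO$-scheme
with geometrically connected fibres of dimension $n\ge1$, let $\cA$ be
an abelian scheme over $\cO$ of relative dimension $g$, and let
$\alpha\colon\cX\to\cA$ be a morphism. From now on $X$ and $A$ denote
the special fibres over $k$. Subvarieties are closed and irreducible,
and points are closed.

Line bundles are written additively. We fix an ample line bundle $L$ on
$A$, and an ample line bundle $H$ on $X$, defined over $\F_q$, such that
$H$ and $H-K_X$ are globally generated. If $\alpha$ is a closed
immersion then $K_X$ is globally generated. One may then take $H=K_X$ if
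$K_X$ is ample, and in any case $K_X$ plus a very ample bundle. A
\emph{section of degree $d$} is a global section of $dH$, and
$\deg Z=(H^{\dim Z}\cdot Z)$. Put
\[
 \delta=(H^n),\qquad \kappa=(K_X\cdot H^{n-1})\le\delta,\qquad
 \lambda=(\alpha^*L\cdot H^{n-1}).
\]
Define $\eps_0=1$ and $\eps_j=(j+1)(j\eps_{j-1}+n+2)+1$ for $1\le j<n$,
and set
\[
 b_n=\sum_{j=2}^n2^{j-1}\eps_1\cdots\eps_{j-1},\qquad c_n=(2n)^{4n^2}.
\]
Since $\eps_j\le4n^2\eps_{j-1}$, we have $\eps_j\le(2n)^{2j}$ and
$b_n\le(2n)^{n^2}$. Our standing assumption is
\begin{equation}\label{eq:p}
 p>\max\bigl\{(e_F+1)c_n\delta,\ (g\,c_n\lambda)^g\bigr\}.
\end{equation}

Fix an $F$-subspace $\cV$ of the Lie algebra of $\cA_F$. In applications
it is spanned by the $p$-adic logarithms of the Mordell--Weil group. We
want to count the set
\[
 \cX(F)_\cV=\{P\in\cX(F):\log\alpha(P)\in\cV\}.
\]
Let $\cW$ be the module of invariant $1$-forms on $\cA$ that annihilate
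$\cV$. It is saturated, so $W=\cW\otimes k$ is a subspace of
$H^0(A,\Omega^1)$ of codimension $\dim\cV$. Invariant forms are closed.
We use the same letter for such a form and for its pullback by $\alpha$.

Let $x\in X$, with maximal ideal $\fm_x$. For $\omega\in W$ there is
$f_\omega\in\fm_x$ with $df_\omega\equiv\omega$ modulo $\fm_x^{p-1}$,
and it is unique modulo $\fm_x^p$. Indeed, Euler's formula integrates
the homogeneous terms of $\omega$ in this range. We put
\[
 \fa_x=(f_\omega:\omega\in W)+\fm_x^p,\qquad
 \mu(x)=\dim_k\cO_{X,x}/\fa_x .
\]
For a subvariety $Z$, let $e_x(Z)$ and $\mult_xZ$ be the Hilbert--Samuel
multiplicities of $\fa_x$ and $\fm_x$ on $\cO_{Z,x}$. Both are zero if
$x\notin Z$, and both extend linearly to cycles. We refer to
\cite[\S\S14, 17]{Mat} for multiplicities. If a section $J$ does not
vanish identically on $Z$, then $Z\cdot J$ is its cycle of zeros on $Z$.

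For a subvariety $Y\subset X$, let $\gen Y\subset A$ be the abelian
subvariety generated by $\alpha(Y)-\alpha(Y)$. We call $Y$
\emph{anomalous} if $\dim Y$ exceeds the dimension of the space
$W|_{\gen Y}$ of restricted forms. In that case
\begin{equation}\label{eq:anom}
 \dim Y\ge1\quad\text{and}\quad\dim Y+\dim\cV>\dim\gen Y.
\end{equation}
We denote by $E\subset X$ the closure of the union of all anomalous
subvarieties of degree at most $c_n\delta$.

\section{Socle sections and their construction}

A subvariety $Z$ is a global algebraic object, while the ideals $\fa_x$
are local and come from transcendental functions. The following notion
links the two. It plays the part of the controllable inclusions of
\cite{BN}.

\begin{Def}
A section $J$ of a line bundle on $X$ is a \emph{socle section} for a
subvariety $Z$ if it does not vanish identically on $Z$ and, in local
trivializations,
\[
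 \fm_xJ\subset\fa_x+I_{Z,x}\qquad\text{for every }x\in Z.
\]
\end{Def}

Two elementary estimates explain why we look for such sections.

\begin{Prop}\label{prop:cut}
If $J$ is a socle section for $Z$ and $\dim Z\ge1$, then for every $x$
\[
 e_x(Z)\le\mult_xZ+2e_x(Z\cdot J).
\]
\end{Prop}

\begin{proof}
Let $x\in Z$, $S=\cO_{Z,x}$ and $\fa=\fa_xS$. If $J(x)\ne0$ then $\fa$
is the maximal ideal, and $e_x(Z)=\mult_xZ$. Otherwise $u=J^2$ lies in
$\fa$. Then $u\fa^t\subset\fa^{t+1}$, whence
\[
 \len S/(\fa^{t+1}+uS)\ge\len S/\fa^{t+1}-\len S/\fa^t .
\]
Compare the coefficients of $t^{\dim Z-1}$ and use the associativity
formula on the left. This gives
$e_x(Z)\le e_x(Z\cdot u)=2e_x(Z\cdot J)$.
\end{proof}

\begin{Prop}\label{prop:count}
Let $Z$ be an effective cycle of pure dimension $m$. Then
$\mult_xZ\le\deg Z$ for every $x$, and
\[
 \sum_{x\in\cX(\F_q)}\mult_xZ\le(q+1)^m\deg Z.
\]
\end{Prop}

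\begin{proof}
Suppose a linear system of sections of degree $d$ has a finite base
locus $S$. Then $m$ general members meet $Z$ in a finite set, with
intersection multiplicity at least $\mult_xZ$ at each $x\in S$. Hence
$\sum_{x\in S}\mult_xZ\le d^m\deg Z$.

Let $u_0,\dots,u_N$ be a basis of the sections of $H$, defined over
$\F_q$. It defines a finite morphism to $\mathbb P^N$. The two claims
follow by taking the sections of degree one that vanish at $x$, and the
span of the sections $u_i^qu_j-u_iu_j^q$, respectively.
\end{proof}

Thus it is enough to find a socle section of small degree on each
subvariety not contained in $E$. We do so by alternating two operations.

\subsection{Radical extension}

We say that a subvariety $U$ of codimension $c$ is \emph{$s$-regular} if
there are $c$ sections of degree $s$ that vanish on $U$ and generate its
ideal at its generic point. In particular $X$ is $0$-regular. As $H$ is
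globally generated, an $s$-regular subvariety is $s'$-regular for all
$s'\ge s$. If $U$ is $s$-regular of dimension $m\ge1$, with $s\ge1$,
then
\begin{equation}\label{eq:bezout}
 \deg U\le s^c\delta,\qquad(\alpha^*L\cdot H^{m-1}\cdot U)\le s^c\lambda.
\end{equation}
To see this, cut $X$ by the $c$ sections in turn, keeping each time a
component that contains $U$. The process ends at $U$, so every cut is
proper. The inequalities follow because $H$ and $\alpha^*L$ are nef.

The next lemma extracts a radical at a cost linear in the degree. Its
proof is the familiar global generation argument for test ideals
\cite{BMS,Kee,Mus}. For local parameters of small degree in projective
space, compare \cite{Chi}.

\begin{Lem}\label{lem:radical}
Let $U$ be an irreducible component, of codimension $c\ge1$, of the
common zero set of some sections of degree $d$. Then $U$ is
$(cd+n+2)$-regular.
\end{Lem}

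\begin{proof}
Let $(R,\fn)$ be the local ring of $X$ at the generic point of $U$, and
trivialize $H$ and $K_X$ over $R$. The given sections generate an
$\fn$-primary ideal $I$. Fix $t$ with $\fn^t\subset I$, and fix sections
$y_1,\dots,y_c$ of some degree $b$ that generate $\fn$.

Let $Q$ be a large power of $p$, and put
$\fn^{[Q]}=(y_1^Q,\dots,y_c^Q)$. This ideal contains $\fn^{c(Q-1)+1}$.
Take a longest product of the given sections, with repetitions allowed,
that is not in $\fn^{[Q]}$. It has fewer than $cQ$ factors, and it
multiplies $I\supset\fn^t$ into $\fn^{[Q]}$. Multiplying it by a
suitable monomial in the $y_j$ of length less than $t$, we obtain a
section $h$ with
\[
 h\notin\fn^{[Q]},\qquad h\fn\subset\fn^{[Q]}.
\]
The sections $hy_j$ have a common degree $l\le cdQ+tb$.

Let $\Phi$ be the $Q$-th power Frobenius of $X$, and let
$\Tr\colon\Phi_*K_X\to K_X$ be its trace map. The $R$-module $\Phi_*R$
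is free, and every $R$-linear map $\Phi_*R\to R$ has the form
$\Tr(u\,\cdot\,)$ for some $u$ \cite[\S1.3]{BK}. Consequently
$\Tr(w\,\Phi_*R)\subset\fn$ if and only if $w\in\fn^{[Q]}$. Write the
image of
\[
 \Tr(hy_j\,\cdot\,)\colon\Phi_*(K_X-lH)\longrightarrow K_X
\]
as $\cJ_j\otimes K_X$, with $\cJ_j$ an ideal sheaf. Then
$\cJ_jR\subset\fn$, while
\[
 \sum_j\cJ_jR=\Tr(h\fn\,\Phi_*R)\supset\Tr(h\fn^{[Q]}\Phi_*R)
 =\fn\Tr(h\,\Phi_*R)=\fn .
\]

Put $s=cd+n+1$ and $\mathcal G=\Phi_*(K_X-lH)\otimes sH$. For
$1\le i\le n$, the projection formula gives
\[
 H^i(X,\mathcal G\otimes(-iH))=H^i\bigl(X,K_X+(Q(s-i)-l)H\bigr).
\]
Here $Q(s-i)-l\ge Q-tb$, so these groups vanish for large $Q$ by Serre's
theorem. By Castelnuovo--Mumford regularity with respect to the ample,
globally generated bundle $H$ \cite[Theorem 1.8.5]{Laz}, the sheaf
$\mathcal G$ is globally generated. So is its quotient
$\cJ_j\otimes(K_X+sH)$, and hence, after tensoring with $H-K_X$, so is
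$\cJ_j\otimes(s+1)H$. Thus $\fn$ is generated by sections of degree
$s+1$ vanishing on $U$. By Nakayama's lemma $c$ of them suffice.
\end{proof}

Taking $d=1$ and $U$ a point, we see that every point of $X$ is
$(2n+2)$-regular.

\subsection{Jacobian extension}

The fact that a Jacobian lies in the socle, which is central to
\cite{BN}, remains true in characteristic $p$.

\begin{Lem}\label{lem:socle}
Let $f_1,\dots,f_n$ lie in the maximal ideal $\fm$ of
$k[[z_1,\dots,z_n]]$. Then
$\fm\Jac(f)\subset(f_1,\dots,f_n)+\fm^p$.
\end{Lem}

\begin{proof}
Changing the $f_i$ by elements of $\fm^p$ changes $\Jac(f)$ by an
element of $\fm^{p-1}$. By prime avoidance we may therefore assume that
$B=k[[z]]/(f)$ is finite-dimensional. Tate's formula
\cite[Appendix]{MR}, \cite{SS} provides a linear form $\eta$ on $B$ such
that the pairing $\eta(uv)$ is nondegenerate and
$\Tr_{B/k}(u)=\eta(\Jac(f)u)$. If $u\in\fm$, then $uv$ is nilpotent for
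every $v$, so $\eta(\Jac(f)uv)=0$. Hence $\Jac(f)u=0$ in $B$.
\end{proof}

For sections $s_0,\dots,s_c$ of degree $s$, with $s_0\ne0$, put
\[
 \begin{aligned}
 \Wr(s_0,\dots,s_c)&=s_0^{c+1}\,d(s_1/s_0)\wedge\dots\wedge d(s_c/s_0)\\
 &=\sum_{j=0}^c(-1)^js_j\,ds_0\wedge\dots\wedge\widehat{ds_j}\wedge\dots
 \wedge ds_c .
 \end{aligned}
\]
The second expression is computed in any local trivialization. It shows
that $\Wr$ is a regular section of $\Omega^c_X\otimes(c+1)sH$.

We call a subvariety $U$ \emph{nondegenerate} if the forms in $W$ span
$\Omega^1_{k(U)/k}$ over $k(U)$, and \emph{degenerate} otherwise.

\begin{Lem}\label{lem:jacobian}
A nondegenerate $s$-regular subvariety $U$ of codimension $c$ has a
socle section of degree $(c+1)s+1$. If $X$ is nondegenerate, it has a
socle section in $H^0(X,K_X)$.
\end{Lem}

\begin{proof}
Let $s_1,\dots,s_c$ be as in the definition of regularity, and let $s_0$
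be a section of degree $s$ that is nonzero on $U$. Choose
$\omega_1,\dots,\omega_{n-c}\in W$ forming a basis of
$\Omega^1_{k(U)/k}$. Then
\[
 J=\Wr(s_0,\dots,s_c)\wedge\omega_1\wedge\dots\wedge\omega_{n-c}
\]
is a section of $K_X+(c+1)sH$ that is nonzero at a general point of $U$.
At any $x\in U$ we have, in formal coordinates,
\[
 J\equiv s_0\Jac(s_1,\dots,s_c,f_{\omega_1},\dots,f_{\omega_{n-c}})
 \pmod{I_{U,x}+\fm_x^{p-1}}.
\]
By Lemma~\ref{lem:socle}, $J$ is a socle section for $U$. The case
$c=s=0$ is the second claim. For the first, multiply $J$ by a section of
$H-K_X$ that is nonzero on $U$.
\end{proof}

\subsection{Degenerate subvarieties}

It remains to see where the Jacobian extension can fail. In
characteristic zero this is answered by Ax \cite{Ax} and Ran
\cite{Ran1}. We follow their argument, using degree bounds to rule out
inseparability.

\begin{Prop}\label{prop:ax}
Every degenerate $(2n)^{2n}$-regular subvariety is contained in $E$.
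\end{Prop}

\begin{proof}
Put $s(m)=(2n)^{4n-2m}$, so that $s(m)\ge(2n)^{2n}\ge2n+2$ for $m\le n$.
We show by induction on $m$ that a degenerate $s(m)$-regular subvariety
$U$ of dimension $m$ lies in $E$. Points are nondegenerate, so let
$m\ge1$. Write $s=s(m)$ and $c=n-m$, and let $s_1,\dots,s_c$ be the
sections given by regularity. By \eqref{eq:bezout},
\begin{equation}\label{eq:degU}
 s(m-1)\deg U\le c_n\delta,\qquad
 (\alpha^*L\cdot H^{m-1}\cdot U)\le c_n\lambda .
\end{equation}
Choose $\omega_1,\dots,\omega_\rho\in W$ forming a basis of the
$k(U)$-span of $W$ in $\Omega^1_{k(U)/k}$. Then $\rho<m$, and every
$\omega\in W$ can be written on $U$ as
\begin{equation}\label{eq:relation}
 \omega=\varphi_1\omega_1+\dots+\varphi_\rho\omega_\rho,\qquad
 \varphi_i\in k(U).
\end{equation}

Suppose first that the $\varphi_i$ are constant for every $\omega$. Then
the image of $W$ in $\Omega^1_{k(U)/k}$ has dimension $\rho$ over $k$.
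By \eqref{eq:p}, \eqref{eq:degU} and Lemma~\ref{lem:forms} of the
Appendix, a form that vanishes on $U$ vanishes on $\gen U$. So
$\dim W|_{\gen U}\le\rho<m$, and $U$ is anomalous. Since
$\deg U\le c_n\delta$, we get $U\subset E$.

Otherwise, fix $\omega$ and $i$ such that $\varphi=\varphi_i$ is not
constant. We first bound its degree. Take a general point $y\in U$ and a
section $s_0$ of degree $s$ with $s_0(y)\ne0$. Since $y$ is $s$-regular,
there are sections $t_1,\dots,t_{m-\rho}$ of degree $s$, vanishing at
$y$, whose differentials complete
$ds_1,\dots,ds_c,\omega_1,\dots,\omega_\rho$ to a basis of $T_y^*X$.
Consider
\[
 \Wr(s_0,\dots,s_c,t_1,\dots,t_{m-\rho})\wedge\omega_1\wedge\dots\wedge
 \omega_\rho ,
\]
a section of $K_X+(n-\rho+1)sH$ that is nonzero at $y$. Replacing
$\omega_i$ by $\omega$ multiplies its restriction to $U$ by $\varphi$.
Since $(n+1)s+1\le s(m-1)$, it follows that $\varphi=a/b$ on $U$, with
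$a$ and $b$ sections of degree $s(m-1)$.

If $d\varphi=0$, then $\varphi$ is a $p$-th power in $k(U)$. Its polar
divisor on the normalization of $U$ is then nonzero and divisible by
$p$, and it is dominated by the divisor of $b$. This gives
$p\le s(m-1)\deg U$, contrary to \eqref{eq:p} and \eqref{eq:degU}. Hence
$d\varphi\ne0$.

Let $U^\circ\subset U$ be a dense smooth open set on which
$s_1,\dots,s_c$ generate the ideal of $U$, the $\omega_j$ are
independent, the $\varphi_j$ are regular, and $b$ and $d\varphi$ do not
vanish. For $y\in U^\circ$, let $D_y\subset T_yU$ be the common kernel
of the $\omega_j$. It is nonzero, and it is annihilated by all of $W$.
Differentiating \eqref{eq:relation} gives
$\sum d\varphi_j\wedge\omega_j=0$. Contracting with $\xi\in D_y$ gives
$\sum d\varphi_j(\xi)\,\omega_j=0$, so $d\varphi(\xi)=0$.

Now let $U_y$ be the component through $y$ of
$U\cap\{a-\varphi(y)b=0\}$. Its ideal at $y$ is generated by
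$s_1,\dots,s_c$ and $a-\varphi(y)b$, so it is $s(m-1)$-regular of
dimension $m-1$. At each $y'\in U_y\cap U^\circ$ its tangent space is
$\ker d\varphi$, which contains $D_{y'}$. So $U_y$ is degenerate, and
$U_y\subset E$ by induction. Thus $U^\circ\subset E$, and $E$ is closed.
\end{proof}

\subsection{Alternating the two extensions}

An arbitrary subvariety $Z$ need not be regular in any small degree. We
therefore apply the two extensions to the variety cut out by the
low-degree equations of $Z$, until the Jacobian no longer vanishes
on~$Z$.

\begin{Prop}\label{prop:good}
Every subvariety $Z\not\subset E$ of codimension $j<n$ has a socle
section of degree $\eps_j$.
\end{Prop}

\begin{proof}
For $0\le i\le j$, let $T_i$ be the common zero set of all sections of
degree $\eps_i$ that vanish on $Z$. As $H$ is globally generated,
$T_0\supset\dots\supset T_j\supset Z$. Let $\gamma_i$ be the least
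codimension of a component of $T_i$ containing $Z$. Then
$\gamma_0\le\dots\le\gamma_j\le j$. Let $i$ be the first index with
$\gamma_i\le i$, and let $U\supset Z$ be a component of $T_i$ of
codimension $\gamma_i$.

If $i=0$, then $U=X$, which is $0$-regular. If $i\ge1$, then
$\gamma_{i-1}\ge i$, so $\gamma_{i-1}=\gamma_i=i$ and $U$ is also a
component of $T_{i-1}$. By Lemma~\ref{lem:radical} it is
$(i\eps_{i-1}+n+2)$-regular. In both cases $U$ is $(2n)^{2n}$-regular
and is not contained in $E$. It is therefore nondegenerate by
Proposition~\ref{prop:ax}, and Lemma~\ref{lem:jacobian} gives a socle
section $J$ for $U$ of degree $\eps_i$.

If $J$ vanished on $Z$, it would vanish on $T_i\supset U$, which it does
not. Since $I_U\subset I_Z$, it follows that $J$ is a socle section for
$Z$. Finally, multiply $J$ by a section of degree $\eps_j-\eps_i$ that
is nonzero on $Z$.
\end{proof}

\section{Counting points}

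We first bound the numbers $\mu(x)$, both individually and in total. We
then show that $\mu(x)$ bounds the number of points of $\cX(F)_\cV$
reducing to $x$.

\subsection{Multiplicities in the special fibre}

\begin{Prop}\label{prop:mult}
Suppose $E\ne X$. Then $\mu(x)\le c_n\delta$ for every $x\notin E$, and
\[
 \sum_{x\in\cX(\F_q)\setminus E}(\mu(x)-1)\le\kappa\,(q+1)^{n-2}(q+1+b_n).
\]
\end{Prop}

\begin{proof}
By Proposition~\ref{prop:ax}, $X$ is nondegenerate. So it has a socle
section $J_0\in H^0(X,K_X)$. Let $Z_1$ be the divisor of $J_0$. Given an
effective cycle $Z_j$ of codimension $j<n$, discard its components
contained in $E$. Replace each remaining component $Z$ by $Z\cdot J_Z$,
where $J_Z$ comes from Proposition~\ref{prop:good}, and extend linearly.
The result is an effective cycle $Z_{j+1}$ of codimension $j+1$. These
cycles do not depend on any choice of point, and
\begin{equation}\label{eq:degZ}
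 \deg Z_j\le\eps_1\cdots\eps_{j-1}\,\kappa .
\end{equation}

Let $x\notin E$. Since $\fm_xJ_0\subset\fa_x$, adjoining $J_0$ to
$\fa_x$ lowers the colength by at most one. If $J_0(x)\ne0$, then
$\mu(x)=1$. Otherwise $\cO_{X,x}/(J_0)$ is Cohen--Macaulay, so the
colength of $\fa_x$ in this ring is at most its multiplicity $e_x(Z_1)$.
In either case $\mu(x)\le1+e_x(Z_1)$.

The discarded components do not contain $x$. So
Proposition~\ref{prop:cut} gives
$e_x(Z_j)\le\mult_xZ_j+2e_x(Z_{j+1})$ for $j<n$, while
$e_x(Z_n)=\mult_xZ_n$. Therefore
\begin{equation}\label{eq:mu}
 \mu(x)\le1+\sum_{j=1}^n2^{j-1}\mult_xZ_j .
\end{equation}
By \eqref{eq:degZ} and Proposition~\ref{prop:count},
$\mu(x)\le1+(1+b_n)\kappa\le c_n\delta$. Summing \eqref{eq:mu} over $x$
and using the same proposition, we bound $\sum(\mu(x)-1)$ by
\[
 \kappa\sum_{j=1}^n2^{j-1}\eps_1\cdots\eps_{j-1}(q+1)^{n-j}
 \le\kappa\,(q+1)^{n-2}(q+1+b_n).\qedhere
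\]
\end{proof}

\subsection{Points in a residue polydisc}

The next lemma replaces Coleman's Newton polygon argument.

\begin{Lem}\label{lem:disc}
Let $x\in\cX(\F_q)$ and suppose that $p>(e_F+1)\mu(x)$. Then at most
$\mu(x)$ points of $\cX(F)_\cV$ reduce to $x$.
\end{Lem}

\begin{proof}
Write $\mu=\mu(x)$, and normalize the valuation by $v(p)=1$. We may
assume that there is one such point $P_0$. Choose formal coordinates
$z=(z_1,\dots,z_n)$ over $\cO$ centred at $P_0$. They identify the
points reducing to $x$ with $(\pi\cO)^n$.

For $\omega\in\cW$, let $G_\omega\in F[[z]]$ be the primitive of
$\omega$ vanishing at $0$. By Euler's formula, its coefficients of
degree $i$ lie in $i^{-1}\cO$. Its value at a point $P$ of the polydisc
is $\omega(\log\alpha(P)-\log\alpha(P_0))$, so it vanishes at the points
we are counting. Its part of degree less than $p$ is integral and
reduces to $f_\omega$.

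Let $\mathfrak b\subset\F_q[z]$ be the ideal generated by the
lowest-degree forms of the elements of $\fa_x$, taken over $\F_q$. It
has colength $\mu$ and contains all forms of degree $\mu$. So it is
generated by forms of degree at most $\mu$. Let $h\in\mathfrak b$ be a
nonzero form of degree $j\le\mu$. Since $j<p$, the form $h$ is congruent
modulo $\fm_x^{j+1}$ to a polynomial combination of the $f_\omega$.
Lifting, we get an $\cO[z]$-linear combination $G$ of the $G_\omega$
whose coefficients of degree $i$
\begin{itemize}
\item lie in $\pi\cO$ if $i<j$, and reduce to those of $h$ if $i=j$;
\item lie in $\cO$ if $i<p$;
\item have valuation at least $-t$ if $p^t\le i<p^{t+1}$.
\end{itemize}

By hypothesis there is a rational number $\theta$ with
$1/(p-\mu)<\theta<1/(e_F\mu)$. Take a finite extension of $F$ containing
an element $\varpi$ of valuation $\theta$. Let $\cO'$ be its ring of
integers and $k'$ its residue field, and put
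$\widetilde G(u)=\varpi^{-j}G(\varpi u)$. The coefficients of
$\widetilde G$ of degree $i<j$ have valuation at least
$1/e_F-\mu\theta>0$. Those of degree $j<i<p$ have valuation at least
$\theta$. For $p^t\le i<p^{t+1}$ with $t\ge1$, the valuation is at least
\[
 (i-\mu)\theta-t>\frac{p^t-\mu}{p-\mu}-t\ge0,
\]
and the left side tends to infinity with $i$. Thus $\widetilde G$
belongs to the ring $\cO'\langle u\rangle$ of restricted power series,
and its reduction is $h(u)$.

Let $S$ be any finite set of the points being counted. Their coordinates
$u=z/\varpi$ lie in $\cO'$. The image $\Lambda$ of the evaluation map
$\cO'\langle u\rangle\to(\cO')^S$ is free of rank $\#S$, because
polynomials separate points. Every $\widetilde G$ maps to zero, so
$\Lambda\otimes k'$ is a quotient of $k'[u]/\mathfrak b\,k'[u]$. Hence
$\#S\le\mu$.
\end{proof}

\subsection{The Chabauty--Coleman bound}

\begin{Thm}\label{thm:main}
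Assume \eqref{eq:p} and $E\ne X$. Then the number of points of
$\cX(F)_\cV$ whose reduction lies outside $E$ is at most
\begin{equation}\label{eq:main}
 \#\cX(\F_q)+\kappa\,(q+1)^{n-2}\,(q+1+b_n).
\end{equation}
\end{Thm}

\begin{proof}
By Proposition~\ref{prop:mult} and \eqref{eq:p}, Lemma~\ref{lem:disc}
applies at every $x\in\cX(\F_q)\setminus E$. So the number in question
is at most the sum of $\mu(x)$ over these points.
Proposition~\ref{prop:mult} bounds this sum by \eqref{eq:main}.
\end{proof}

We turn to rational points. Let $X_0$ be a smooth, geometrically
irreducible subvariety of dimension $n$ in an abelian variety $A_0$ over
a number field $F_0$, and suppose that $A_0(F_0)$ has rank at most $r$.
For a finite place $w$ with completion $F$, let $N_w$ be the number of
points of $X_0(F)$ lying in the closure of $A_0(F_0)$. Clearly
$\#X_0(F_0)\le N_w$.

\begin{Cor}\label{cor:rational}
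\textup{(a)} Suppose that $X_0\subset A_0$ has good reduction
$\cX\subset\cA$ at $w$, that \eqref{eq:p} holds, and that all
subvarieties of $X$ of positive dimension satisfy \eqref{eq:chab}. Then
$N_w$ is at most \eqref{eq:main}.

\textup{(b)} Suppose that $r\ge1$ and that all subvarieties of $X_0$
over $\overline\Q$ of positive dimension satisfy \eqref{eq:chab}. Then
for all but finitely many $w$ the number $N_w$ is at most
\eqref{eq:main}, with $\kappa=(K_{X_0}^n)$.
\end{Cor}

\begin{proof}
Let $\cV$ be the span of $\log A_0(F_0)$. Then $\dim\cV\le r$, and $\cV$
contains the logarithm of the closure of $A_0(F_0)$. By \eqref{eq:anom},
$E$ is empty as soon as \eqref{eq:chab} holds for the
positive-dimensional subvarieties of $X$ of degree at most $c_n\delta$.
This proves (a).

In (b), $X_0$ contains no translate of a nonzero abelian subvariety. Its
Gauss map is therefore finite \cite{Ran2}, and $K_{X_0}$ is ample.
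Spread out over an open subset of the spectrum of the integers of $F_0$,
taking $H=K_X$ and an ample $L$ defined on $A_0$. Then $\delta$ and
$\lambda$ do not depend on $w$, so \eqref{eq:p} holds for almost all
$w$.

In a fixed projective embedding, subvarieties of bounded degree are cut
out as sets by forms of bounded degree. So those of degree at most
$c_n\delta$ in the geometric fibres all occur in one family of finite
type over the base. The failure of \eqref{eq:chab} is a constructible
condition on this family, because $\gen Y$ is the $g$-fold sum of $Y-Y$.
It does not occur over the generic point of the base. By Chevalley's
theorem it occurs over only finitely many $w$.
\end{proof}

Part (a) with $F_0=\Q$ and $H=K_X$ is \eqref{eq:intro}. Our last
application uses a morphism $\alpha$ that need not be an immersion.

\begin{Cor}
Let $C$ be a curve of genus $g$ over $\Q$ whose Jacobian has rank $r$,
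and let $1\le d<g$ with $d+r\le g$. Let $p>(g\,c_d\,(6g)^d)^g$ be a
prime of good reduction at which the Jacobian has geometrically simple
reduction. Then the number of effective rational divisors of degree $d$
on $C$ whose reduction does not move in a pencil is at most
\[
 \#C^{(d)}(\F_p)+(6g)^d\,(p+1)^{d-2}\,(p+1+b_d).
\]
In particular, this bounds $\#C^{(d)}(\Q)$ if the reduction of $C$ has
geometric gonality greater than $d$.
\end{Cor}

\begin{proof}
We may assume that there is a rational effective divisor of degree $d$,
and we use it to map the symmetric power $\cX$ to the Jacobian. Let
$\cV$ be as in the previous proof. By simplicity and \eqref{eq:anom},
every anomalous subvariety is contracted by $\alpha$. So $E$ lies in the
proper closed set of divisors that move in a pencil.

It remains to choose $H$ and $L$. For a line bundle $M$ on the reduced
curve, let $M^{[d]}$ be the vector bundle on $X$ with fibre $H^0(M|_D)$
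at $D$. Let $N(M)$ be the line bundle obtained by descending
$M^{\boxtimes d}$. Then $K_X=\det K_C^{[d]}$ and
$\det(M+M')^{[d]}=\det M^{[d]}+N(M')$. Put
\[
 H=K_X+N(2K_C)=\det(2K_C)^{[d]}+N(K_C).
\]
The bundles $N(K_C)$ and $N(2K_C)$ are ample and globally generated. The
bundle $(2K_C)^{[d]}$ is globally generated because $4g-4\ge2g-1+d$. So
$H$ has the required properties.

Let $L$ be the theta bundle, $\vartheta=\alpha^*L$, and $\xi$ the class
of the divisors passing through a fixed point. Then
$K_X\equiv\vartheta+(g-d-1)\xi$, $N(M)\equiv(\deg M)\xi$ and
$(\vartheta^i\xi^{d-i})=g!/(g-i)!$; see \cite[Chapters VII,
VIII]{ACGH}. Hence $H\equiv\vartheta+(5g-5-d)\xi$, and $\kappa$,
$\delta$ and $\lambda$ are at most $(6g)^d$. Thus \eqref{eq:p} holds,
and Theorem~\ref{thm:main} applies.
\end{proof}

\section{Appendix}

In characteristic $p$, a nonzero invariant form can vanish on a
subvariety that generates $A$. The lemma below, used in
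Proposition~\ref{prop:ax}, shows that this forces the degree to be
large. It is the only source of the exponent $g$ in \eqref{eq:p}. A
statement of this kind for curves also plays a role in \cite{CP}.

\begin{Lem}\label{lem:forms}
Let $Y\subset X$ be a subvariety of dimension $m\ge1$, and put
$\ell=(\alpha^*L\cdot H^{m-1}\cdot Y)$. If $p>(g\ell)^g$, then every
invariant form $\omega$ on $A$ whose pullback vanishes in
$\Omega^1_{k(Y)/k}$ vanishes on $\gen Y$.
\end{Lem}

\begin{proof}
Put $B=\gen Y$ and $b=\dim B$. We may assume $b\ge1$. Cut $Y$ by $m-1$
general sections of degree one. This gives an effective $1$-cycle, none
of whose components lies in the singular locus of $Y$. Each component
$C$ satisfies $(\alpha^*L\cdot C)\le\ell$, and $\omega$ vanishes on its
normalization $\widetilde C$.

These components generate $B$. Indeed, let $B'\subset B$ be the sum of
the subvarieties $\gen C$. Let $\psi\colon Y\to A/B'$ be the induced
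map, and let $M$ be very ample on $A/B'$. The map $\psi$ contracts every
$C$, so $(\psi^*M\cdot H^{m-1}\cdot Y)=0$. If $\psi$ were not constant,
$\psi^*M$ would be represented by a nonzero effective divisor on $Y$,
and this number would be positive. Hence $B'=B$.

Next we choose components $C_1,\dots,C_b$, with repetitions allowed,
such that $S_j=\alpha(C_1)+\dots+\alpha(C_j)$ has dimension $j$ for each
$j$. This is possible by induction. If no component increases the
dimension of $S_j$, then $S_j$ is stable under every
$\alpha(C)-\alpha(C)$, hence under $B$, and so $j\ge b$. After a
translation we obtain a surjective, generically finite sum map
\[
 \Sigma\colon\widetilde C_1\times\dots\times\widetilde C_b
 \longrightarrow B.
\]
Invariant forms are additive, so $\Sigma^*\omega=0$. It therefore
suffices to show that $\Sigma$ is separable.

Let $x_1,\dots,x_b$ be the projections $A^b\to A$. By the theorem of the
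cube \cite{Mum}, the numerical class of $f^*L$ is a quadratic function
of the homomorphism $f$. Hence
\[
 (x_1+\dots+x_b)^*L+\sum_{i<j}(x_i-x_j)^*L\equiv b\sum_ix_i^*L .
\]
All the terms are nef. Pulling back to the product of the curves and
taking top self-intersections gives
\[
 \deg\Sigma\cdot(L^b\cdot B)\le b^b\,b!\prod_i(\alpha^*L\cdot C_i)
 \le b!\,(b\ell)^b .
\]
By Riemann--Roch on $B$ we have $(L^b\cdot B)\ge b!$. Thus
$\deg\Sigma\le(g\ell)^g<p$, and $\Sigma$ is separable.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACGH} E.~Arbarello, M.~Cornalba, P.~Griffiths, J.~Harris,
\emph{Geometry of algebraic curves I}, Springer, 1985.

\bibitem{Ax} J.~Ax, Some topics in differential algebraic geometry I:
Analytic subgroups of algebraic groups, \emph{Amer. J. Math.} 94 (1972).

\bibitem{BC} J.~Balakrishnan, J.~Caro, A refined Chabauty--Coleman bound
for surfaces, preprint, 2025.

\bibitem{Bin} G.~Binyamini, Multiplicity estimates, analytic cycles and
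Newton polytopes, preprint, 2014.

\bibitem{BN} G.~Binyamini, D.~Novikov, Intersection multiplicities of
Noetherian functions, \emph{Adv. Math.} 231 (2012).

\bibitem{BMS} M.~Blickle, M.~Musta\c t\u a, K.~Smith, Discreteness and
rationality of $F$-thresholds, \emph{Michigan Math. J.} 57 (2008).

\bibitem{BK} M.~Brion, S.~Kumar, \emph{Frobenius splitting methods in
geometry and representation theory}, Birkh\"auser, 2005.

\bibitem{CP} J.~Caro, H.~Pasten, A Chabauty--Coleman bound for surfaces,
\emph{Invent. Math.} 234 (2023).

\bibitem{Cha} C.~Chabauty, Sur les points rationnels des courbes
alg\'ebriques de genre sup\'erieur \`a l'unit\'e, \emph{C. R. Acad. Sci.
Paris} 212 (1941).

\bibitem{Chi} A.~Chistov, Efficient construction of local parameters of
irreducible components of an algebraic variety in nonzero
characteristic, \emph{Zap. Nauchn. Sem. POMI} 326 (2005).

\bibitem{Col} R.~Coleman, Effective Chabauty, \emph{Duke Math. J.} 52
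(1985).

\bibitem{Dog} N.~Dogra, Unlikely intersections and the Chabauty--Kim
method over number fields, \emph{Math. Ann.} 389 (2024).

\bibitem{GK} A.~Gabrielov, A.~Khovanskii, Multiplicity of a Noetherian
intersection, in \emph{Geometry of differential equations}, Amer. Math.
Soc., 1998.

\bibitem{GGK} Z.~Gao, T.~Ge, L.~K\"uhne, The uniform Mordell--Lang
conjecture, preprint, 2021.

\bibitem{GM} J.~Gunther, J.~Morrow, Irrational points on random
hyperelliptic curves, preprint, 2017.

\bibitem{Kee} D.~Keeler, Fujita's conjecture and Frobenius amplitude,
\emph{Amer. J. Math.} 130 (2008).

\bibitem{Kla} M.~Klassen, \emph{Algebraic points of low degree on curves
of low rank}, thesis, University of Arizona, 1993.

\bibitem{Koh} J.~J.~Kohn, Subellipticity of the $\bar\partial$-Neumann
problem on pseudo-convex domains: sufficient conditions, \emph{Acta
Math.} 142 (1979).

\bibitem{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I},
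Springer, 2004.

\bibitem{Mat} H.~Matsumura, \emph{Commutative ring theory}, Cambridge
University Press, 1986.

\bibitem{MR} B.~Mazur, L.~Roberts, Local Euler characteristics,
\emph{Invent. Math.} 9 (1970).

\bibitem{Mum} D.~Mumford, \emph{Abelian varieties}, Oxford University
Press, 1970.

\bibitem{Mus} M.~Musta\c t\u a, The non-nef locus in positive
characteristic, in \emph{A celebration of algebraic geometry}, Amer.
Math. Soc., 2013.

\bibitem{Nes} Yu.~Nesterenko, Modular functions and transcendence
questions, \emph{Sb. Math.} 187 (1996).

\bibitem{Par} J.~Park, Effective Chabauty for symmetric powers of
curves, preprint, 2016.

\bibitem{Ran1} Z.~Ran, On subvarieties of abelian varieties,
\emph{Invent. Math.} 62 (1981).

\bibitem{Ran2} Z.~Ran, The structure of Gauss-like maps,
\emph{Compositio Math.} 52 (1984).

\bibitem{SS} G.~Scheja, U.~Storch, \"Uber Spurfunktionen bei
vollst\"andigen Durchschnitten, \emph{J. Reine Angew. Math.} 278/279
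(1975).

\bibitem{Sik} S.~Siksek, Chabauty for symmetric powers of curves,
\emph{Algebra Number Theory} 3 (2009).

\end{thebibliography}

\end{document}
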